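\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\ai}{asymptotically isometric}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\ulim}{\lim_{n,\,\cU}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\cell}[1]{\mbox{\small\begin{tabular}{@{}c@{}}#1\end{tabular}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}


\title[Dual spaces and the weak fixed point property]
{Dual Banach spaces which fail the weak fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}
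\subjclass[2020]{Primary 47H10, 46B04. Secondary 46B03, 46B20, 46B22}
\keywords{Nonexpansive mapping, weak fixed point property,
\ai\ copy of $\ell_1$, isometric copy of $L_1$, strong regularity}

\begin{abstract}
A real dual Banach space fails the weak fixed point property for
nonexpansive mappings if and only if it contains an isometric copy
of~$L_1$. The proof also shows that every strongly regular space has the
weak fixed point property. Duality is essential: $L_1$ has an equivalent
locally uniformly rotund norm for which the property fails.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The following diagram shows how copies of $\ell_1$ in a real Banach
space~$X$, and copies of $L_1$ in~$X^*$, decide whether $X^*$ has the weak
fixed point property (w-FPP) for nonexpansive mappings. The two
implications from the right-hand column to the middle column are proved in
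this paper.
\[
\begin{array}{ccccc}
\cell{$X$ contains $\ell_1$\\ isomorphically}
&\Longleftrightarrow&
\cell{$X^*$ contains $L_1$\\ isomorphically}
&\Longleftrightarrow&
\cell{some renorming of\\ $X^*$ fails the w-FPP}
\\[14pt]
\Big\Uparrow&&\Big\Uparrow&&\Big\Uparrow
\\[10pt]
\cell{$X$ contains $\ell_1$\\ asymptotically\\ isometrically}
&\Longleftrightarrow&
\cell{$X^*$ contains $L_1$\\ isometrically}
&\Longleftrightarrow&
\cell{$X^*$ fails the w-FPP}
\end{array}
\]
\medskip

The upper left equivalence is the theorem of Pe\l czy\'nski~\cite{P} and
Hagler~\cite{H}. The lower left one is due to Dilworth, Girardi and
Hagler~\cite{DGH}, the real case going back to unpublished work of Hagler.
Since Alspach~\cite{A} had shown that $L_1$ fails the w-FPP, they concluded
that $X^*$ fails it whenever $X$ contains an \ai\ copy of~$\ell_1$.
On the positive side, the theorems of Browder~\cite{Bro},
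G\"ohde~\cite{Goh} and Kirk~\cite{Ki} from 1965 give fixed points under
uniform convexity or normal structure, and Maurey~\cite{M} treated the
reflexive subspaces of~$L_1$. Dom\'{\i}nguez Benavides and
Jap\'on~\cite{DJ} showed that an isometric copy of $L_1$ is the only
obstruction to the w-FPP in variable Lebesgue spaces. The long-standing
case of a general reflexive space was settled in a preprint of
OpenAI~\cite{O} from September 2026. A note of Tanaka~\cite{T} presents an
extension to spaces with the Radon--Nikod\'ym property (we quote it from
\cite[Section~6]{Ba}), and Barroso~\cite{Ba} has since established the
w-FPP for all spaces isomorphic to~$c_0$.

Theorem~\ref{th:main} below solves the problem for all dual spaces: $X^*$
fails the w-FPP only if it contains $L_1$, and with it Alspach's example,
isometrically. Thus, for instance, every strictly convex dual space and
every smooth dual space has the w-FPP. The theorem is derived from a result
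about arbitrary Banach spaces, Theorem~\ref{th:general}, which also gives
the w-FPP for all strongly regular spaces. The theorems on reflexive spaces
and on the Radon--Nikod\'ym property are special cases and are not used in
the proof, although several ideas of~\cite{O} are; these are listed in
Remark~\ref{rem:credit}. Proposition~\ref{prop:example} shows that the
characterization does not extend to spaces which are not duals.

\section{Notation and Terminology}\label{S:notation}

Throughout, $X$ and $Y$ are real Banach spaces. A complex space is covered
by passing to its underlying real space. We write $B(X)$ for the closed
unit ball of~$X$ and $L_1$ for $L_1[0,1]$ with its usual norm. Subspaces
are closed. A subspace $Z$ of $Y^*$ is {\it $1$-norming\/} if
\[
\|y\|=\sup\{f(y)\colon f\in B(Z)\}\qquad\text{for each } y\in Y .
\]
The two basic examples are $Z=Y^*$ and, when $Y=X^*$, the canonical image
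of $X$ in~$X^{**}$.

A sequence $(z_k)$ in $B(X)$ is an {\it \ai\ copy of~$\ell_1$\/} if, for
some null sequence $(\e_k)$ in $(0,1)$,
\begin{equation}\label{eq:ai}
\Big\|\sum_{k=1}^m a_kz_k\Big\|\ \ge\ \sum_{k=1}^m(1-\e_k)|a_k|
\end{equation}
for all $m$ and all scalars $a_1,\dots,a_m$. This is condition~(A1)
of~\cite{DGH}.

A mapping $T\colon K\to K$, where $K\subset Y$, is {\it nonexpansive\/} if
$\|Tx-Ty\|\le\|x-y\|$ for all $x,y\in K$. The space $Y$ has the {\it fixed
point property\/} (FPP) if each nonexpansive self-map of each nonempty
closed bounded convex subset of $Y$ has a fixed point. It has the {\it weak
fixed point property\/} (w-FPP) if this holds for the nonempty weakly
compact convex subsets. A nonempty weakly compact convex set $K$ is
{\it minimal\/} for $T\colon K\to K$ if $T$ maps no nonempty proper closed
convex subset of $K$ into itself. An {\it approximate fixed point
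sequence\/} is a sequence $(x_n)$ in $K$ with $\|Tx_n-x_n\|\to0$.

A {\it slice\/} of a bounded convex set $C\subset Y$ is a nonempty set of
the form $\{u\in C\colon g(u)>\alpha\}$ with $g\in Y^*$ and
$\alpha\in\mathbb R$. A {\it convex combination of slices\/} is a set
$\sum_{i=1}^m\theta_iS_i$, where the $S_i$ are slices of $C$ and the
$\theta_i$ are positive with sum one. The space $Y$ is {\it strongly
regular\/} if each nonempty closed bounded convex subset of $Y$ has convex
combinations of slices of arbitrarily small diameter. Strong regularity is
an isomorphic invariant. It is implied by the point of continuity property
and hence by the Radon--Nikod\'ym property; see~\cite{GGMS}.

A norm is {\it locally uniformly rotund\/} (LUR) if $\|y_k-y\|\to0$
whenever $\|y_k\|=\|y\|=1$ and $\|y_k+y\|\to2$. Equivalently,
$\|y_k-y\|\to0$ whenever
\[
2\|y_k\|^2+2\|y\|^2-\|y_k+y\|^2\to0 .
\]
The second formulation shows that the $\ell_2$-sum of two LUR spaces is
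LUR, and that $(\|\cdot\|^2+s(\cdot)^2)^{1/2}$ is LUR when $\|\cdot\|$ is
LUR and $s$ is a continuous seminorm. By a theorem of Kadec, each separable
Banach space has an equivalent LUR norm. For this material see
\cite[Chapter~II]{DGZ}.

\section{Main Result}\label{S:main}

\begin{theorem}\label{th:main}
The following conditions on a Banach space $X$ are equivalent.
\begin{enumerate}
\item[\rm(a)] $X^*$ fails the w-FPP.
\item[\rm(b)] $X$ contains an \ai\ copy of $\ell_1$.
\item[\rm(c)] $X^*$ has a subspace linearly isometric to $L_1$.
\item[\rm(d)] Some nonempty weakly compact convex subset of $X^*$ admits a
fixed point free isometry into itself.
\end{enumerate}
\end{theorem}

\noindent
The new implication, from (a) to (b), is a special case of the next
theorem, in which $Y$ need not be a dual space.

\begin{theorem}\label{th:general}
Suppose that a Banach space $Y$ fails the w-FPP. Then
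\begin{enumerate}
\item[\rm(i)] each $1$-norming subspace of $Y^*$ contains an \ai\ copy
of~$\ell_1$;
\item[\rm(ii)] there is a nonempty closed convex set $C\subset B(Y)$ such
that each convex combination of slices of $C$ has diameter two.
\end{enumerate}
\end{theorem}

\noindent
We need two known facts and four lemmas.

\begin{fact}\label{fact:DGH}
{\rm(Dilworth, Girardi and Hagler \cite[Theorem~2]{DGH})}
The space $L_1$ embeds linearly and isometrically into $X^*$ exactly when
$X$ contains an \ai\ copy of~$\ell_1$.
\end{fact}

\begin{fact}\label{fact:GK}
{\rm(Goebel \cite{Goe}, Karlovitz \cite{Ka})}
If $K$ is minimal for a nonexpansive mapping and $(x_n)$ is an approximate
fixed point sequence in~$K$, then $\|x_n-x\|\to\diam K$ for each $x\in K$.
\end{fact}

\begin{lemma}\label{lem:setup}
Let $Y$ fail the w-FPP and let $Z$ be a $1$-norming subspace of~$Y^*$. Then
there exist
\begin{enumerate}
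\item[\rm(1)] a weakly compact convex set $K\subset Y$, with $0\in K$ and
$\diam K=1$, which is minimal for a nonexpansive mapping $T\colon K\to K$,
\item[\rm(2)] a weakly null approximate fixed point sequence $(x_n)$
in~$K$,
\item[\rm(3)] a sequence $(f_n)$ in $B(Z)$ such that $f_n(x_n-x)\to1$ for
each $x\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a fixed point free nonexpansive self-map $T$ of a nonempty weakly
compact convex set. By Zorn's lemma this set has a subset $K$ which is
minimal for~$T$, and $K$ is not a singleton. Fix $x_0\in K$ and let $x_n$
be the fixed point in $K$ of the strict contraction
$x\mapsto \frac1nx_0+(1-\frac1n)Tx$. Then $(x_n)$ is an approximate fixed
point sequence, and we pass to a weakly convergent subsequence. Conjugating
$T$ by a translation and a dilation, we obtain (1) and~(2).

The smallest subset of $K$ which contains $0$ and is closed under $T$ and
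under taking midpoints is countable; list it as $(q_i)_{i\ge1}$. Its
closure is convex and $T$-invariant, and so equals~$K$. Put
$q=\sum_i2^{-i}q_i\in K$. By Fact~\ref{fact:GK} there are $f_n\in B(Z)$
with $f_n(x_n-q)\to1$. Thus
\[
\sum_{i=1}^\infty2^{-i}\big(1-f_n(x_n-q_i)\big)
=1-f_n(x_n-q)\longrightarrow0 .
\]
All terms of the series are nonnegative because $\diam K=1$. Hence
$f_n(x_n-q_i)\to1$ for each~$i$, and (3) follows by density.
\end{proof}

The objects of Lemma~\ref{lem:setup} remain fixed until the end of the
proof of Theorem~\ref{th:general}, as does a free ultrafilter $\cU$
on~$\mathbb N$. For $0<\lambda\le1$, let $\cA_\lambda$ be the set of all
mappings $\Phi\colon K\to K$ such that
\[
\|\Phi(x)-\Phi(y)\|\le\lambda\|x-y\|\quad(x,y\in K)
\qquad\text{and}\qquad
\ulim\|\Phi(x_n)-x_n\|\le1-\lambda .
\]

\begin{lemma}\label{lem:maps}
The classes $\cA_\lambda$ have the following properties.
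\begin{enumerate}
\item[\rm(1)] If $\Phi\in\cA_\lambda$ and $\Psi\in\cA_\mu$, then
$\Phi\circ\Psi\in\cA_{\lambda\mu}$.
\item[\rm(2)] If $b\in K$ and $0<t\le1$, then $x\mapsto(1-t)b+tx$ belongs
to~$\cA_t$.
\item[\rm(3)] The set $\{\Psi(0)\colon\Psi\in\cA_1\}$ is norm dense in~$K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\Phi\circ\Psi$ is $\lambda\mu$-Lipschitz and that
\[
\|\Phi(\Psi(x_n))-x_n\|\le\lambda\|\Psi(x_n)-x_n\|+\|\Phi(x_n)-x_n\| .
\]
The limit of the right-hand side along $\cU$ is at most
$\lambda(1-\mu)+1-\lambda=1-\lambda\mu$. The mapping in (2) is
$t$-Lipschitz and moves each $x\in K$ by $(1-t)\|b-x\|\le1-t$. Finally,
$\cA_1$ contains~$T$, is closed under pointwise convex combinations, and is
closed under composition by~(1). So the set in (3) is nonempty, convex and
$T$-invariant. The same is true of its closure, which therefore equals $K$
by minimality.
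\end{proof}

For $\Phi\in\cA_\lambda$, let $\Phi_\infty\in K$ be the weak limit of
$(\Phi(x_n))$ along~$\cU$. Define
\[
D=\Big\{\frac{\Phi_\infty-\Phi(0)}{\lambda}\colon
0<\lambda\le1,\ \Phi\in\cA_\lambda\Big\}
\qquad\text{and}\qquad
C=\overline{\conv}\,D .
\]
Since $\|\Phi(x_n)-\Phi(0)\|\le\lambda\|x_n\|\le\lambda$, we have
$C\subset B(Y)$. For $g\in Y^*$ put
\[
\rho(g)=\sup\{g(u)\colon u\in C\} .
\]
The central step is to show that $C$ is symmetric.

\begin{lemma}\label{lem:sym}
For each $\Phi\in\cA_\lambda$ and each $y\in K$,
\begin{equation}\label{eq:first}
\frac{\Phi_\infty-\Phi(y)}{\lambda}\in C
\end{equation}
and
\begin{equation}\label{eq:second}
\frac{\Phi(0)-\Phi(y)}{\lambda}\in C .
\end{equation}
Moreover, $C=-C$.
\end{lemma}

\begin{proof}
Let $\Psi\in\cA_1$. Then $\Phi\circ\Psi\in\cA_\lambda$, and
$(\Phi\circ\Psi)_\infty=\Phi_\infty$ because $\|\Psi(x_n)-x_n\|\to0$
along~$\cU$. Hence $\lambda^{-1}\big(\Phi_\infty-\Phi(\Psi(0))\big)\in D$.
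By Lemma~\ref{lem:maps}(3) we may let $\Psi(0)$ tend to~$y$, which
gives~\eqref{eq:first}.

By the separation theorem, \eqref{eq:second} will follow once we show that
\begin{equation}\label{eq:goal}
g\big(\Phi(0)-\Phi(y)\big)\le\lambda\rho(g)
\end{equation}
for each $g\in B(Y^*)$. Fix such a~$g$. For $b\in K$ and $0\le t\le1$ put
\[
h_n(b,t)=g\Big(\Phi\big((1-t)b+tx_n\big)-\Phi\big((1-t)b+ty\big)\Big)
-\lambda t\rho(g) .
\]
If $t>0$, then the mapping $x\mapsto\Phi((1-t)b+tx)$ belongs to
$\cA_{\lambda t}$ by Lemma~\ref{lem:maps}. Applying \eqref{eq:first} to
this mapping, we get
\[
\ulim h_n(b,t)\le0 ,
\]
and this is trivially true for $t=0$ as well. Since $\diam K=1$,
\[
|h_n(b,t)-h_n(b',t')|\le2\|b-b'\|+3|t-t'|
\]
for all~$n$. So if $L\subset K$ is norm compact and $\delta>0$, then by
using a finite net in $L\times[0,1]$ we see that
\[
\{n\colon h_n\le\delta\text{ on }L\times[0,1]\}\in\cU .
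\]
In particular, this set of integers is infinite.

Let $\e>0$. Choose inductively $n_1<n_2<\cdots$ so that
\begin{equation}\label{eq:choice}
h_{n_j}\le2^{-j}\e\ \text{ on }L_j\times[0,1],
\quad\text{where}\quad
L_j=\conv\{y,x_{n_1},\dots,x_{n_{j-1}}\} .
\end{equation}
The sequence $(x_{n_j})$ is weakly null, so by Mazur's theorem there are
nonnegative numbers $t_1,\dots,t_m$ with sum one such that
$\|\sum_{j=1}^mt_jx_{n_j}\|<\e$. We pass from $y$ to this convex
combination one term at a time, setting
\[
y_j=\sum_{i\le j}t_ix_{n_i}+\sum_{i>j}t_iy\qquad(0\le j\le m) .
\]
Then $y_0=y$ and $\|y_m\|<\e$. For $1\le j\le m$ there is $b_j\in L_j$ with
$(1-t_j)b_j=\sum_{i<j}t_ix_{n_i}+\sum_{i>j}t_iy$, and so
\[
y_j=(1-t_j)b_j+t_jx_{n_j}
\qquad\text{and}\qquad
y_{j-1}=(1-t_j)b_j+t_jy .
\]
Therefore \eqref{eq:choice} gives
\[
g\big(\Phi(y_j)-\Phi(y_{j-1})\big)
=\lambda t_j\rho(g)+h_{n_j}(b_j,t_j)
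\le\lambda t_j\rho(g)+2^{-j}\e .
\]
Summing over $j$ and using $\|\Phi(0)-\Phi(y_m)\|<\e$, we obtain
\[
g\big(\Phi(0)-\Phi(y)\big)\le\lambda\rho(g)+2\e .
\]
This proves \eqref{eq:goal} and hence~\eqref{eq:second}.

Now take $y=x_n$ in \eqref{eq:second} and pass to the weak limit
along~$\cU$. As $C$ is weakly closed,
$\lambda^{-1}(\Phi(0)-\Phi_\infty)\in C$. Thus $-D\subset C$, and
consequently $C=-C$.
\end{proof}

\begin{lemma}\label{lem:slices}
For each slice $S$ of $C$,
\begin{equation}\label{eq:osc}
\ulim\ \sup_{u\in S}f_n(u)=1
\qquad\text{and}\qquad
\ulim\ \inf_{u\in S}f_n(u)=-1 .
\end{equation}
Consequently, for each $g\in Y^*$ and each $t\in\mathbb R$,
\begin{equation}\label{eq:oct}
\ulim\rho(g+tf_n)=\rho(g)+|t| .
\end{equation}
\end{lemma}

\begin{proof}
Since $C$ is the closed convex hull of $D$, the slice $S$ contains a point
$u=\lambda^{-1}(\Phi_\infty-\Phi(0))$ with $\Phi\in\cA_\lambda$. Put
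\[
u_n=\frac{\Phi(x_n)-\Phi(0)}{\lambda} .
\]
By \eqref{eq:second} and the symmetry of~$C$, each $u_n$ lies in~$C$. Also
$u_n\to u$ weakly along~$\cU$, so $\{n\colon u_n\in S\}\in\cU$. Now
\[
\lambda f_n(u_n)\ge f_n\big(x_n-\Phi(0)\big)-\|\Phi(x_n)-x_n\| .
\]
By Lemma~\ref{lem:setup}(3) and the definition of~$\cA_\lambda$, the limit
of the right-hand side along $\cU$ is at least $1-(1-\lambda)=\lambda$.
Since $|f_n|\le1$ on~$C$, this proves the first equality in~\eqref{eq:osc}.
The second is the first applied to $-S$, which is a slice of $C$ by
Lemma~\ref{lem:sym}.

Clearly $\rho(g+tf_n)\le\rho(g)+|t|$. On the other hand, \eqref{eq:osc} for
the slice $\{u\in C\colon g(u)>\rho(g)-\delta\}$ shows that the limit in
\eqref{eq:oct} is at least $\rho(g)-\delta+|t|$ for each $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:general}]
For (i), let $Z$ be a $1$-norming subspace of $Y^*$ and carry out the
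construction above. We select $g_1,g_2,\dots$ from among the functionals
$f_n\in B(Z)$ so that
\begin{equation}\label{eq:induct}
\rho\Big(\sum_{k=1}^m\sigma_k2^kg_k\Big)\ \ge\ \sum_{k=1}^m(2^k-2^{-k})
\end{equation}
for each $m$ and all signs $\sigma_1,\dots,\sigma_m\in\{-1,1\}$. For $m=0$
this reads $\rho(0)\ge0$. Suppose that $g_1,\dots,g_{m-1}$ have been
selected. Apply \eqref{eq:oct} with $t=\pm2^m$ to each of the finitely many
functionals $g=\sum_{k<m}\sigma_k2^kg_k$. This yields a single index $n$
such that
\[
\rho(g\pm2^mf_n)\ge\rho(g)+2^m-2^{-m}
\]
for all these $g$ and both signs. Take $g_m=f_n$.

Given scalars $a_1,\dots,a_m$, choose signs with $a_k=\sigma_k|a_k|$. Since
$\sum_{k=1}^m2^{-k}<1$, by \eqref{eq:induct} there is $u\in C$ with
\[
\sum_{k=1}^m2^k\big(1-\sigma_kg_k(u)\big)<1 .
\]
Each term is nonnegative because $\|u\|\le1$. So
$\sigma_kg_k(u)>1-2^{-k}$ for each $k\le m$, and
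\[
\Big\|\sum_{k=1}^ma_kg_k\Big\|
\ \ge\ \sum_{k=1}^m|a_k|\,\sigma_kg_k(u)
\ \ge\ \sum_{k=1}^m(1-2^{-k})|a_k| .
\]
Thus $(g_k)$ is an \ai\ copy of $\ell_1$ in~$Z$.

For (ii), carry out the construction with $Z=Y^*$. Let
$\sum_{i=1}^m\theta_iS_i$ be a convex combination of slices of $C$ and let
$\e>0$. By \eqref{eq:osc} there are an index $n$ and points
$u_i,v_i\in S_i$ such that $f_n(u_i-v_i)>2-\e$ for each $i\le m$. Then
$\|\sum_i\theta_iu_i-\sum_i\theta_iv_i\|>2-\e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Theorem~\ref{th:general}(i), with $Y=X^*$ and with the canonical image of
$X$ as the $1$-norming subspace, shows that (a) implies~(b). That (b)
implies (c) is Fact~\ref{fact:DGH}. Alspach~\cite{A} constructed a fixed
point free isometry of a nonempty weakly compact convex subset of $L_1$
into itself, so (c) implies~(d). Finally, (d) implies (a) by definition.
\end{proof}

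\begin{remark}\label{rem:credit}
Mappings which asymptotically fix an approximate fixed point sequence were
considered by Bruck~\cite{Bru}. The following devices come from the proof
in~\cite{O}: composing such mappings with convex combinations; returning to
a base point by a convex combination of approximate fixed points which are
selected before their weights are known; replacing the terms of that
combination one at a time and telescoping; and the averaging which produces
the functionals in Lemma~\ref{lem:setup}(3). In~\cite{O} they serve to
build an infinite weighted tree which is incompatible with weak compactness
of the unit ball. The new ingredients here are the set $C$ and its
symmetry. They replace the tree, and they allow the functionals to be
combined with arbitrary signs. Equation~\eqref{eq:oct} is a form of
octahedrality, in the sense of Godefroy~\cite{God}, for the
seminorm~$\rho$, and extracting $\ell_1$ from such a condition is a
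familiar argument.
\end{remark}

\begin{remark}
A reflexive space contains no copy of $\ell_1$, and its closed bounded
convex subsets are weakly compact. So the theorem of~\cite{O}, that
reflexive spaces have the FPP, follows from Theorem~\ref{th:general}(i).
This derivation uses only Fact~\ref{fact:GK} and textbook functional
analysis.
\end{remark}

\begin{remark}
A weak-star closed subspace of $X^*$ is itself a dual space. Hence the copy
of $L_1$ in Theorem~\ref{th:main} can be found inside the weak-star closed
linear span of any nonempty weakly compact convex set which admits a fixed
point free nonexpansive self-map.
\end{remark}

\begin{remark}
The necessary conditions of Theorem~\ref{th:general} are not sufficient for
failure of the w-FPP: the space $c_0$ satisfies both. In particular,
Barroso's theorem~\cite{Ba} does not follow from ours. We do not know
whether a Banach space which fails the w-FPP must itself contain an
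isomorphic copy of~$\ell_1$.
\end{remark}

By Theorem~\ref{th:main}, any isometric property which passes to subspaces
and fails in $L_1$ is sufficient for the w-FPP of a dual space. Here are
three such properties.

\begin{corollary}\label{cor:geometry}
A dual Banach space has the w-FPP if it is strictly convex, or if it is
G\^ateaux smooth, or if weak and norm convergence of sequences agree on its
unit sphere.
\end{corollary}

Dowling and Lennard~\cite{DL} proved that a space containing an \ai\ copy
of $\ell_1$ fails the FPP. Together with Theorem~\ref{th:general}(i) and
Fact~\ref{fact:DGH}, this relates the fixed point properties of a space to
those of its duals.

\begin{corollary}\label{cor:duality}
Let $X$ be a Banach space.
\begin{enumerate}
\item[\rm(1)] If $X$ has the FPP, then $X^*$ has the w-FPP.
\item[\rm(2)] If $X^*$ has the FPP, then $X$ has the w-FPP.
\item[\rm(3)] If $X$ fails the w-FPP, then $X^{**}$ contains $L_1$
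isometrically.
\end{enumerate}
\end{corollary}

Next come the isomorphic consequences, which complete the diagram of the
Introduction.

\begin{corollary}\label{cor:iso}
Every strongly regular Banach space has the w-FPP. Furthermore, the
following conditions on a Banach space $X$ are equivalent.
\begin{enumerate}
\item[\rm(1)] No subspace of $X$ is isomorphic to $\ell_1$.
\item[\rm(2)] No subspace of $X^*$ is isomorphic to $L_1$.
\item[\rm(3)] $X^*$ has the w-FPP in every equivalent norm.
\item[\rm(4)] $X^*$ has the w-FPP in every equivalent dual norm.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is immediate from Theorem~\ref{th:general}(ii).
Conditions (1) and (2) are equivalent by \cite{P} and~\cite{H}. If (1)
holds, then $X^*$ is strongly regular \cite[Chapter~VI]{GGMS}, and (3)
follows. Plainly (3) implies~(4). If (1) fails, then $X$ has an equivalent
norm in which it contains $\ell_1$ isometrically, and the corresponding
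dual norm fails the w-FPP by Theorem~\ref{th:main}.
\end{proof}

For example, the James tree space $JT$ is separable, has a nonseparable
dual, and contains no copy of~$\ell_1$~\cite{J}. So $JT^*$ has the w-FPP in
every equivalent norm, although it lacks the Radon--Nikod\'ym property.

The permanence of the w-FPP under direct sums has been studied under
additional geometric hypotheses on the summands; see~\cite{W}. For dual
spaces none is needed.

\begin{corollary}\label{cor:sums}
Let $(X_i)_{i\in I}$ be Banach spaces such that each $X_i^*$ has the w-FPP.
Then the $\ell_p$-sum of the spaces $X_i^*$ has the w-FPP for
$1\le p<\infty$, and also for $p=\infty$ if $I$ is finite.
\end{corollary}

\begin{proof}
The sum is a dual space. Suppose that it fails the w-FPP.

If $p<\infty$, let $J=(J_i)$ be a linear isometric embedding of $L_1$ into
the sum, as provided by Theorem~\ref{th:main}. For disjointly supported
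$u,v\in L_1$,
\[
\|u\|+\|v\|=\big\|\big(\|J_i(u+v)\|\big)_i\big\|_p
\le\big\|\big(\|J_iu\|+\|J_iv\|\big)_i\big\|_p\le\|u\|+\|v\| ,
\]
which forces $\|J_i(u+v)\|=\|J_iu\|+\|J_iv\|$ for each~$i$. Fix $i$ with
$J_i\ne0$. Then $\nu(A)=\|J_i1_A\|$ is additive and dominated by Lebesgue
measure, so it is an absolutely continuous measure, and
$\|J_iu\|=\int|u|\,d\nu$ for simple functions~$u$. Thus $\nu\ne0$ and
$X_i^*$ contains an isometric copy of $L_1(\nu)$, which is isometric
to~$L_1$. This contradicts the w-FPP of~$X_i^*$.

If $p=\infty$, we may assume by induction that $I=\{1,2\}$. By
Theorem~\ref{th:main}, the unit ball of $X_1\oplus_1X_2$ contains a
sequence $z_k=(u_k,v_k)$ satisfying~\eqref{eq:ai}. After passing to a
subsequence and perhaps interchanging the two spaces, we have
$\e_k<\frac13\le\|u_k\|$ for all~$k$. Since $\|v_k\|\le1-\|u_k\|$,
\[
\Big\|\sum_ka_ku_k\Big\|
\ge\sum_k\big(1-\e_k-\|v_k\|\big)|a_k|
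\ge\sum_k(1-3\e_k)\|u_k\|\,|a_k| .
\]
So $(u_k/\|u_k\|)$ is an \ai\ copy of $\ell_1$ in~$X_1$, contradicting the
w-FPP of~$X_1^*$.
\end{proof}

We close by showing that Corollary~\ref{cor:geometry}, and with it the
equivalence of (a) and (c) in Theorem~\ref{th:main}, breaks down for spaces
which are not duals. The mappings $R_n$ below are variants of Alspach's
mapping~\cite{A}, and an infinite average of such mappings was used by
Burns, Lennard and Sivek~\cite{BLS}. The norm $p$ is modelled on the
renorming of $\ell_1$ studied in \cite{DJLT} and~\cite{L}.

\begin{proposition}\label{prop:example}
There is a Banach space $Y$ isomorphic to $L_1$ which fails the w-FPP
although $Y$ is LUR and $Y^*$ is strictly convex.
\end{proposition}

\begin{proof}
Equip $\Omega=[-1,1]^{\mathbb N}$ with the product of the normalized
Lebesgue measures and denote its coordinate functions by~$\omega_n$. Let
$(E,\|\cdot\|)$ be the space of mean-zero functions in $L_1(\Omega)$; it is
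isomorphic to~$L_1$. Let $Q_m\colon E\to E$ be the contraction which
integrates out the first $m-1$ coordinates. Then $Q_1$ is the identity and
$Q_mQ_n=Q_{\max(m,n)}$. The functions in $E$ which depend on finitely many
coordinates are dense, and each is annihilated by $Q_m$ for large~$m$.
Hence $\|Q_mh\|\to0$ for each $h\in E$.

We first construct the mapping. The set
$K=\{x\in E\colon|x|\le1\text{ a.e.}\}$ is weakly compact and convex. For
$x\in K$ put
\[
R_nx=\sgn(Q_{n+1}x-\omega_n)
\qquad\text{and}\qquad
Tx=\sum_{n=1}^\infty2^{-n}R_nx .
\]
For $s,s'\in[-1,1]$ we have
\[
\frac12\int_{-1}^1\sgn(s-t)\,dt=s,\qquad
\frac12\int_{-1}^1|\sgn(s-t)-\sgn(s'-t)|\,dt=|s-s'| .
\]
Since $Q_{n+1}x$ does not depend on $\omega_1,\dots,\omega_n$, it follows
that $R_n$ and $T$ map $K$ into~$K$, and that for $x,y\in K$
\begin{equation}\label{eq:R}
\|R_nx\|=1,\qquad \|R_nx-R_ny\|=\|Q_{n+1}(x-y)\| .
\end{equation}
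It follows also that $Q_mR_nx$ equals $R_nx$ when $m\le n$ and equals
$Q_mx$ when $m>n$. Therefore
\begin{equation}\label{eq:QT}
Q_mTx=(1-2^{1-m})\,Q_mx+\sum_{n\ge m}2^{-n}R_nx .
\end{equation}
If $Tx=x$, then $2^{1-m}Q_mx=\sum_{n\ge m}2^{-n}R_nx$ for each~$m$.
Subtracting consecutive equations gives $R_mx=2Q_mx-Q_{m+1}x\to0$, contrary
to~\eqref{eq:R}. So $T$ has no fixed point.

Next we find a whole range of norms for which $T$ is nonexpansive. Let
$\gamma_m=1-2^{-m}$ and $\delta_m=2^{-m}(1-\gamma_m/\gamma_{m+1})>0$, and
define equivalent norms on $E$ by
\[
p(h)=\sup_m\gamma_m\|Q_mh\|,
\qquad
q(h)=\sup_m\big(\gamma_m\|Q_mh\|+\delta_m\|h\|\big) .
\]
Let $x,y\in K$ and $h=x-y$. By \eqref{eq:R} and~\eqref{eq:QT},
\begin{align*}
\gamma_m\|Q_m(Tx-Ty)\|
&\le(1-2^{1-m})\gamma_m\|Q_mh\|+2^{1-m}\gamma_m\|Q_{m+1}h\|\\
&\le(1-2\delta_m)\,p(h) ,
\end{align*}
while $\|Tx-Ty\|\le\|h\|\le2p(h)$. Hence $q(Tx-Ty)\le p(x-y)$. Thus $T$ is
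nonexpansive for every norm lying between $p$ and~$q$, and it remains to
find such a norm which is LUR and has a strictly convex dual.

Take an LUR norm $\|\cdot\|_0$ on $E$ with
$c\|\cdot\|\le\|\cdot\|_0\le\|\cdot\|$ for some $c>0$, and put
\[
N_m(h)=\big(\gamma_m^2\|Q_mh\|^2+\delta_m^2\|h\|_0^2\big)^{1/2},
\qquad N(h)=\sup_mN_m(h) .
\]
Then $p\le N\le q$ and each $N_m$ is an equivalent LUR norm. Suppose that
$N(h_k)=N(h)=1$ and $N(h_k+h)\to2$. Choose $m_k$ with
$N_{m_k}(h_k+h)\to2$; then $N_{m_k}(h_k)\to1$ and $N_{m_k}(h)\to1$. As
$N_m(h)\to0$ when $m\to\infty$, the sequence $(m_k)$ takes only finitely
many values. Along any subsequence on which it is constant we have
$h_k\to h$. So $h_k\to h$, and $N$ is LUR. Note also that
\begin{equation}\label{eq:theta}
\gamma_m\|Q_mh\|\le\theta_mN(h),
\qquad\text{where}\quad\theta_m=(1+c^2\delta_m^2)^{-1/2}<1 .
\end{equation}

Choose functions $w_j\in E$ with dense linear span, each depending on
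finitely many coordinates. Since $Q_mw_j=0$ for all but finitely many~$m$,
we may rescale $w_j$ so that $\|Q_mw_j\|\le2^{-j}(1-\theta_m^2)^{1/2}$ for
all~$m$. Then $Va=\sum_ja_jw_j$ defines a bounded operator
$V\colon\ell_2\to E$ with dense range, and
$\|Q_mVa\|\le(1-\theta_m^2)^{1/2}\|a\|_2$. Let $Y$ be $E$ with the norm
\[
\tn{h}=\inf\big\{\big(N(v)^2+\|a\|_2^2\big)^{1/2}\colon
v\in E,\ a\in\ell_2,\ h=v+Va\big\} .
\]
Clearly $\tn{\cdot}\le N\le q$. If $h=v+Va$, then \eqref{eq:theta} and the
Cauchy--Schwarz inequality give
\[
\gamma_m\|Q_mh\|\le\theta_mN(v)+(1-\theta_m^2)^{1/2}\|a\|_2
\le\big(N(v)^2+\|a\|_2^2\big)^{1/2} .
\]
So $p\le\tn{\cdot}\le q$, and $Y$ fails the w-FPP.

The space $Y$ is a quotient of the LUR space $F=(E,N)\oplus_2\ell_2$. The
infimum defining its norm is attained, because
$a\mapsto N(h-Va)^2+\|a\|_2^2$ is convex, continuous and coercive
on~$\ell_2$. Suppose that $\tn{h_k}=\tn{h}=1$ and $\tn{h_k+h}\to2$.
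Norm-one liftings $H_k,H\in F$ of these vectors satisfy
$\|H_k+H\|_F\to2$, whence $H_k\to H$ and $h_k\to h$. Thus $Y$ is LUR.
Finally, the norm of $Y^*$ is
$f\mapsto\big(N^*(f)^2+\|V^*f\|_2^2\big)^{1/2}$, where $N^*$ is dual
to~$N$. It is strictly convex because $V^*$ is injective.
\end{proof}

Neither this space $Y$ nor its dual contains $L_1$ isometrically, so the
bidual is needed in Corollary~\ref{cor:duality}(3). Moreover $Y^*$ has the
w-FPP, so the hypothesis of Corollary~\ref{cor:duality}(2) cannot be
weakened from the FPP to the w-FPP.

\end{document}
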